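\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbO}{\mathbb{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\up}{{\wedge}}
\newcommand{\down}{{\vee}}
\newcommand{\full}{{\times}}
\newcommand{\emp}{{\circ}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title[Row and column removal in finite classical groups]{Row and column
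removal for decomposition numbers of finite symplectic and orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a unipotent decomposition number of a finite group of type $B$,
$C$, $D$ or ${}^2D$, in large non-defining characteristic, depends only on the
segment of the abacus on which the two labels differ, and is unchanged when
that segment is read backwards. No condition is imposed on the block or on the
Harish-Chandra series, and unitary primes are included. This extends James's
row and column removal rules from general linear groups to symplectic and
orthogonal groups, where removing an entry from a symbol changes the type of
the group. It follows that the four types have the same decomposition numbers,
and that those within any Harish-Chandra series occur within the principal
series of a symplectic group. The proof maps Soergel bimodules to matrix
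factorizations, where Kn\"orrer periodicity compares Weyl groups of different
ranks, and combines the resulting identities with an inequality coming from
Howe duality.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be one of the groups $\mathrm{SO}_{2n+1}(q)$, $\mathrm{Sp}_{2n}(q)$,
$\mathrm{O}^\pm_{2n}(q)$ with $q$ odd, and let $\ell$ be a prime not dividing
$q$. We are interested in the multiplicities with which simple modules occur in
the reductions modulo $\ell$ of the unipotent characters of $G$.

\smallskip

Write $d$ for the order of $q$ modulo $\ell$. For odd $d$, Gruber and Hiss
\cite{GrH} expressed these numbers in terms of $q$-Schur algebras. For even
$d$, the unitary primes, there is no general formula. The numbers have been
computed in small rank \cite{OW,DM20} and for a family of blocks of weight two
\cite{DN21}. Dudas and Norton \cite{DN23} showed that they are values of
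Kazhdan--Lusztig polynomials when the two labels lie in one Harish-Chandra
series and are small with respect to $d$. Eteve \cite{Et26} recently proved
that for large $\ell$ they depend on $q$ and $\ell$ only through the
corresponding root of unity.

\smallskip

For $\mathrm{GL}_n(q)$, one of the basic structural results is James's rule
\cite[Rule 5.8]{Ja}: a first row or first column common to two partitions can
be erased without changing the decomposition number. Dudas and Malle observed
the same behaviour in their tables for $\mathrm{SU}_n(q)$, $n\le 10$
\cite[Prop.~6.7]{DM15}. We prove such a rule for symplectic and orthogonal
groups. Reading the abacus of a symbol from left to right turns it into a word
in four letters. Our main result, Theorem~\ref{thm:main}, says that for large
$\ell$
$$[P_{aYb}:\Delta_{aXb}]\;=\;[P_Y:\Delta_X]\;=\;[P_{\overline Y}:\Delta_{\overline X}],$$
where $a$ and $b$ are arbitrary words and the bar reverses a word. The three
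numbers belong in general to groups of different ranks and types. The theorem
holds in blocks of any defect, and it covers the entries linking different
Harish-Chandra series. Each known decomposition number thereby determines
infinitely many others in all four types, see Section~\ref{sec:main}. The
statement is parallel to the rules of Kraft--Procesi for nilpotent orbits
\cite{KP} and of Enright--Shelton for category $\mathcal O$ \cite{ES}, but we
use neither.

\smallskip

The proof has two parts:
\begin{itemize}
\item[(1)] Harish-Chandra induction and the Weil representation show that
appending a bead to both words cannot decrease the decomposition number;
\item[(2)] three equivalences of monoidal categories give exact identities,
among them the invariance under reversal in types $B$ and $C$.
\end{itemize}
Reversal is an involution, and this forces the inequalities of (1) to be
equalities.

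\smallskip

For (2) we start from the description of unipotent blocks as a twisted trace of
the category of Soergel bimodules \cite{Et24,Et26}. We regard a Soergel
bimodule as a matrix factorization of a Fermat potential. In type $A$ this is
the construction of Khovanov and Rozansky \cite{KR}, see also \cite{Ra,Be}. The
resulting functor is full and loses no information on a large set of rows of
the decomposition matrix. In its target, certain parabolic invariant rings
become invertible, and others become dual to each other, as the exterior powers
do in the calculus of webs \cite{CKM}. This is what relates Weyl groups of
different ranks.

\smallskip

We do not obtain a closed formula for all decomposition numbers at unitary
primes, and our lower bound on $\ell$ is not explicit.

\section{Soergel bimodules and matrix factorizations}\label{sec:mf}

This section does not involve finite groups. We construct a full functor from
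Soergel bimodules to matrix factorizations and determine its effect on twisted
traces.

\subsection{Recollection on Soergel bimodules}

Let $R=\C[x_1,\dots,x_n]$ with $\deg x_i=2$. The Weyl group $W_n$ of type $B_n$
is generated by the transpositions $s_i$ and the sign change $t$ of $x_1$. Its
subgroup $W'_n$ of type $D_n$ is generated by the $s_i$ and $ts_1t$. Let $W$ be
either group. For a set $K$ of simple reflections we have the subgroup $W_K$,
its averaging idempotent $e_K$ and its ring of invariants $R^K$. In $W_n$ we
write $K=(\kappa;\lambda_1,\dots,\lambda_r)$ when
$W_K=W_\kappa\times\mathfrak S_{\lambda_1}\times\dots\times\mathfrak S_{\lambda_r}$,
and speak of a \emph{mirror} of thickness $\kappa$ followed by \emph{strands}
of thickness $\lambda_i$.

\smallskip

Let $\cS(J,K)$ be the category of singular Soergel $(R^J,R^K)$-bimodules and
let $\cH=\cH(W)=\cS(\emptyset,\emptyset)$. We allow morphisms of all degrees,
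so a bimodule is not distinguished from its grading shifts. We use the
following facts \cite{Wi,EW}.
\begin{itemize}
\item The indecomposable objects of $\cH$ are the self-dual bimodules $B_w$,
$w\in W$. Apart from scalars, morphisms between them have positive degree.
\item The functor $B\mapsto R\otimes_{R^J}B\otimes_{R^K}R$ sends distinct
indecomposables of $\cS(J,K)$ to distinct $B_w$.
\item Exchanging the two sides of $B$ gives a bimodule $B^\dagger$ biadjoint to
$B$.
\end{itemize}
Let $R_w$ denote the standard bimodule. The \emph{class} of $B\in\cS(J,K)$ is
$$[B]=|W_K|^{-1}\sum_w (R\otimes B\otimes R:R_w)\,w\ \in\ e_J\,\C W e_K.$$
Classes are multiplicative, and the $[B_w]$ form the Kazhdan--Lusztig basis of
$\C W$.

\subsection{Matrix factorizations}

Fix $k\ge1$ and set
$$N=2k+1,\qquad f=\sum_i x_i^{N+1}.$$
Everything below holds equally for $-f$.

\smallskip

We work in the symmetric monoidal bicategory of graded Landau--Ginzburg models
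\cite{CM,CMM}. An object is a graded polynomial ring $S$ with a potential $g$
of degree $\deg f$ and finite-dimensional Jacobian ring. The dual of $(S,g)$ is
$(S,-g)$. The $1$-morphisms $(S',g')\to(S,g)$ form the triangulated category of
graded matrix factorizations of $g-g'$. A module annihilated by $g-g'$ defines
an object of it, and short exact sequences of such modules give triangles.
Again we allow morphisms of all internal degrees, but we keep track of the
suspension $[1]$.

\smallskip

Kn\"orrer periodicity \cite{Kn} says that the module $\C[y,z]/(y)$ is an
equivalence between $(\C[y,z],yz)$ and the unit object. Hence, by the graded
Morse lemma, an object $\mathbf Q$ whose potential has non-degenerate Hessian
is invertible. In that case $\End(\mathbf X)\to\End(\mathbf X\otimes\mathbf Q)$
is a monoidal equivalence for every $\mathbf X$. Put
$$\bS_\lambda=(\C[x_1,\dots,x_\lambda]^{\mathfrak S_\lambda},f),\qquad
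\bM_\kappa=(\C[x_1,\dots,x_\kappa]^{W_\kappa},f).$$

\begin{lemma}\label{lem:knorrer}
The objects $\bS_N$ and $\bM_k$ are invertible. The $1$-morphisms
$$\mu:\bS_1\otimes\bS_{N-1}\to\bS_N,\qquad \nu:\bM_k\to\bM_{k-1}\otimes\bM_1$$
given by the inclusions of rings of invariants are a perfect pairing and a
perfect copairing. In other words, $\bS_{N-1}\simeq\bS_1^\vee\otimes\bS_N$ and
$\bM_{k-1}\simeq\bM_1^\vee\otimes\bM_k$ through $\mu$ and $\nu$.
\end{lemma}

\begin{proof}
In the elementary symmetric functions $e_1,\dots,e_N$, the quadratic part of
the power sum $p_{N+1}$ is a non-zero multiple of $\sum_i e_ie_{N+1-i}$. So
$\bS_N$ is invertible.

The ring of $\bS_1^\vee\otimes\bS_N$ is $\C[x,e_1,\dots,e_N]$. Define $y_j$ by
$\sum y_jT^j=(\sum e_jT^j)/(1+xT)$. Then $x,y_1,\dots,y_N$ are coordinates and
$y_{N+1}=-xy_N$. The potential $p_{N+1}-x^{N+1}$ is the Newton polynomial in
$y_1,\dots,y_{N+1}$, in which $y_{N+1}$ has a non-zero constant coefficient. It
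therefore equals the potential of $\bS_{N-1}$ in the variables
$y_1,\dots,y_{N-1}$, plus $y_Nz$, where $z$ is a coordinate that can replace
$x$. The bimodule $\mu$ is the quotient by $y_N$, so it is a Kn\"orrer
equivalence.

For $\bM_k$ and $\nu$, apply the same argument to the variables $x_i^2$, with
$k$ in place of $N$.
\end{proof}

\subsection{The functor $\Phi$}

A singular Soergel bimodule is annihilated by $f\otimes1-1\otimes f$ and is
free on each side. We obtain a $2$-functor $\Phi$ which sends $K$ to $(R^K,f)$
and each bimodule to the corresponding matrix factorization.

\smallskip

The next lemma is due to Rasmussen in type $A$, see \cite[Thm.~1.3]{WW}. We
include a proof that applies to any Weyl group.

\begin{lemma}\label{lem:free}
For $B,B'\in\cH$, the left $R$-module $\Ext^i_{R\otimes R}(B,B')$ is free.
\end{lemma}

\begin{proof}
By adjunction and the self-duality of the Koszul complex, it is enough to show
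that the Hochschild homology of $B_w$ is free. Let
$\mathbf G\supset\mathbf B\supset\mathbf T$ be a complex reductive group with
Weyl group $W$, a Borel subgroup and a maximal torus. By
\cite[Thm.~1.2]{WW}, this homology is the intersection cohomology of
$\overline{\mathbf Bw\mathbf B}$, equivariant for conjugation by $\mathbf B$.
Apply the decomposition theorem to
$\mathbf G\times_{\mathbf B}\mathbf G\to\mathbf G$. As an $R^W$-module the
homology becomes a direct sum of modules $H^*_{\mathbf G}(\mathbf G,A)$, with
$A$ a character sheaf.

The constant sheaf is a summand of the Grothendieck--Springer sheaf. By
adjunction, $H^*_{\mathbf G}(\mathbf G,A)$ is then a summand of
$H^*_{\mathbf T}(\mathbf T,\mathrm{res}\,A)$. The parabolic restriction
$\mathrm{res}\,A$ is a direct sum of shifted local systems of rank one
\cite[\S6]{Lu85}, so the latter module is free over $R$. Thus the Hochschild
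homology is free over $R^W$. It is therefore a maximal Cohen--Macaulay
$R$-module, hence free.
\end{proof}

\begin{prop}\label{prop:full}
For $B,B'\in\cS(J,K)$, the map $\Hom(B,B')\to\Hom(\Phi B,\Phi B')$ is
surjective and $\Hom(\Phi B,\Phi B'[1])=0$.
\end{prop}

\begin{proof}
A singular bimodule is naturally a summand of the restriction of
$R\otimes B\otimes R$. So we may assume that $J=K=\emptyset$.

Take a free resolution $(P,\partial)$ of $B$ over $R\otimes R$, of length at
most $n$. Then $\Phi B$ is represented by
$(P,\partial+\sigma_1+\sigma_2+\cdots)$, where $\sigma_j$ raises homological
degree by $2j-1$ and $\partial\sigma_1+\sigma_1\partial=f\otimes1-1\otimes f$.
The complex $\Hom(P,B')$ computes morphisms from $\Phi B$ to $\Phi B'$ and
$\Phi B'[1]$. It has a spectral sequence whose first page is the complex
\begin{equation}\label{eq:E1}
0\to\Ext^n(B,B')\to\dots\to\Ext^1(B,B')\to\Hom(B,B')\to0
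\end{equation}
with differential induced by $\sigma_1$.

Differentiate the relations $\partial^2=0$ and
$\partial\sigma_1+\sigma_1\partial=f\otimes1-1\otimes f$ with respect to the
left variable $x_i$. This shows that the derivative of $\partial$ induces a
null-homotopy on \eqref{eq:E1} of multiplication by $(N+1)x_i^N$. So the
homology of \eqref{eq:E1} has finite length. Its terms are free by
Lemma~\ref{lem:free}, and its length is $n=\dim R$. By the acyclicity lemma
\cite{PS} it is exact except at $\Hom(B,B')$. Both assertions follow.
\end{proof}

From now on $\Phi\cS(J,K)$ denotes the full additive subcategory generated by
the image of $\Phi$. To describe its objects, take $V=V_+\oplus V_-$ with
$\dim V_+=k+1$ and $\dim V_-=k$. Let $W_n$ act on
$$U_n=\det\otimes V^{\otimes n},$$
a sign change acting on the corresponding factor $V$ by $\pm1$ on $V_\pm$. With
$\Gamma=\mathrm{GL}(V_-)\times\mathrm{GL}(V_+)$, Schur--Weyl duality gives
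\begin{equation}\label{eq:SW}
U_n=\bigoplus_{\alpha_1\le k,\ \beta_1\le k+1}
E_{(\alpha,\beta)}\otimes S_{\alpha'}(V_-)\otimes S_{\beta'}(V_+).
\end{equation}
Here the trivial representation is $E_{((n),\emptyset)}$. The inequalities in
\eqref{eq:SW} bound the largest entry of the symbol of $(\alpha,\beta)$, so
they define a union of Lusztig's families.

\begin{corollary}\label{cor:classes}
Let $W=W_n$. We have $\Phi B=0$ if and only if $[B]$ acts by zero on $U_n$. The
other indecomposables of $\cS(J,K)$ have indecomposable and pairwise
non-isomorphic images, and their classes form a basis of
$\Hom_\Gamma(e_KU_n,e_JU_n)$.
\end{corollary}

\begin{proof}
We may again take $J=K=\emptyset$. For the pair $R,R_w$, the complex
\eqref{eq:E1} is the Koszul complex of the partial derivatives of $f$
restricted to the fixed space of $w$, shifted by the codimension of that space.
This restriction is a Fermat polynomial in $c$ variables, say. The Euler
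characteristic is thus $\det(w)N^c$, which is the trace of $w$ on $U_n$. By
Proposition~\ref{prop:full} and additivity on standard filtrations,
$\dim\End(\Phi B)$ is the trace of $[B^\dagger][B]$ on $U_n$. This proves the
first claim. The second follows from fullness, as morphisms between the $B_w$
other than scalars have positive degree.

It remains to see that the annihilator of $U_n$ is spanned by some of the
$[B_w]$. Take a family which does not occur in $U_n$. Its special member has
$\alpha_1>k$, hence has non-zero $W_{k+1}$-invariants. So the corresponding
two-sided cell lies in the tensor ideal generated by $B_{w}$, where $w$ is the
longest element of $W_{k+1}$. This bimodule is killed by $\Phi$, since $U_n$
has no $W_{k+1}$-invariants. The cells obtained in this way have total size
equal to the dimension of the annihilator.
\end{proof}

\subsection{Twisted traces}

Fix a root of unity $\zeta$, a square root $v_0$ of $\zeta$, and put
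$\mathcal O=\C[[v-v_0]]$. Let $\cA$ be a rigid monoidal category with graded
morphism spaces and $\cP$ an $\cA$-bimodule category. For $B,B'\in\cP$,
consider the quotient of $\bigoplus_{Z\in\cA}\mathcal O\otimes\Hom(ZB,B'Z)$ by
the relations
$$(1_{B'}g)\circ h=v^{\deg g}\,h\circ(g1_B)\qquad(h:ZB\to B'Z',\ \ g:Z'\to Z).$$
These are the morphism spaces of a category, the twisted horizontal trace. We
divide them by their $\mathcal O$-torsion, pass to the idempotent completion,
and call the result $\Tr(\cA;\cP)$, or $\Tr(\cA)$ if $\cP=\cA$. A
\emph{generic module} is a module over its extension of scalars to the fraction
field of $\mathcal O$. Since the twist involves only the grading, the
construction is functorial for graded monoidal functors.

\smallskip

The same definition applies to a $2$-category. For $B\in\cS(K,K)$, cyclicity
gives $\Tr(R\otimes B\otimes R)\simeq\Tr(B)^{\oplus|W_K|}$. Thus
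$\Tr(\cS(K,K))$ is a full subcategory of $\Tr(\cH)$, and
$\Tr(\Phi\cS(K,K))$ is a full subcategory of $\Tr(\Phi\cH)$.

\begin{prop}\label{prop:trace}
The functor $\Tr(\cH)\to\Tr(\Phi\cH)$ is full. The generic modules that factor
through it are those vanishing on $\Tr(B)$ whenever $\Phi B=0$.
\end{prop}

\begin{proof}
Fullness follows from Proposition~\ref{prop:full}, and the condition is clearly
necessary. Take a generic module satisfying it. A morphism $ZB\to B'Z$ which
factors through a bimodule $C$ with $\Phi C=0$ gives a morphism of the trace
which factors through $\Tr(CZ^\dagger)$, and so acts by zero. We must show that
every $h:ZB\to B'Z$ with $\Phi h=0$ acts by zero.

Fix $B$, $B'$ and a degree. Let $\mathcal E$ be the finite-dimensional space of
such $h$ of that degree, summed over the indecomposable $Z$ with $\Phi Z\ne0$.
View $h\in\mathcal E$ as a map $Z\to B'ZB^\dagger$ and decompose the target
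into indecomposables $Z_i$. This writes $h=\sum_i h_i\circ(g_i1_B)$ with
$g_i:Z\to Z_i$ homogeneous and $\Phi g_i=0$. The terms with $\Phi Z_i=0$ act by
zero. In the other terms $\deg g_i>0$, and in the trace they equal
$v^{-\deg g_i}(1_{B'}g_i)\circ h_i$, where
$(1_{B'}g_i)\circ h_i\in\mathcal E$.

So the operators attached to a basis of $\mathcal E$ form a vector $c$
satisfying $c=\Omega c$, for a matrix $\Omega$ over $v^{-1}\C[v^{-1}]$. Since
$\det(1-\Omega)\neq0$, we get $c=0$.
\end{proof}

\section{Unipotent characters and their decomposition numbers}\label{sec:groups}

Throughout, $q$ and $\ell$ are odd and $\ell\nmid q$. We set up the
combinatorics, recall the link with twisted traces, and prove the inequality
announced in the introduction.

\subsection{Combinatorics}

A \emph{word} is a finite sequence of letters $\emp,\up,\down,\full$, in
positions $0,1,2,\dots$. It encodes a symbol drawn on an abacus with two rows.
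The letter $\emp$ carries no bead, $\up$ carries one in the top row, $\down$
one in the bottom row, and $\full$ one in each row. (These words record the
whole abacus and differ from the up-down diagrams of \cite{DN23}.)

\smallskip

A word with $b$ beads is \emph{even} or \emph{odd} according to the parity of
$b$. Its \emph{rank} is the sum of the positions of its beads minus
$\lfloor(b-1)^2/4\rfloor$. Its \emph{defect} is the number of $\up$ minus the
number of $\down$. The words $X$, $\full X$ and $X\emp$ represent the same
symbol. We use three commuting involutions:
\begin{itemize}
\item $X^\op$ is obtained by exchanging $\up$ and $\down$;
\item $\overline X$ is $X$ read backwards;
\item $X^*$ is obtained from $\overline X$ by exchanging $\emp$ and $\full$.
\end{itemize}

Two words are \emph{compatible} if they have the same length, number of beads
and rank, and their defects are congruent modulo $4$. We write $X<Y$ if the
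multiset of bead positions of $X$ is strictly dominated by that of $Y$. If the
multisets are equal, $X$ and $Y$ are in the same \emph{family}. The order is
preserved by $X\mapsto\overline X$ and reversed by $X\mapsto X^*$.

\subsection{Decomposition numbers}

We use Lusztig's parametrization, normalized as in \cite{Pa19}. An odd word $X$
of rank $n$ labels a unipotent character $\Delta_X=\Delta_{X^\op}$ of
$\mathrm{Sp}_{2n}(q)$ or $\mathrm{SO}_{2n+1}(q)$. An even word labels a
character of $\mathrm O^+_{2n}(q)$ or $\mathrm O^-_{2n}(q)$, according to
whether its defect is $0$ or $2$ modulo $4$, and then
$\Delta_{X^\op}=\mathrm{sgn}\otimes\Delta_X$. Harish-Chandra series are given
by the defect, and Harish-Chandra induction moves one bead one step to the
right in all possible ways.

\smallskip

By \cite{BDT} and Clifford theory, the indecomposable projective modules $P_Y$
in the unipotent blocks have the same labels as the unipotent characters. For
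compatible words set $D(X,Y)=[P_Y:\Delta_X]$. With the description of the order
on families in \cite{GI}, the labelling is characterized by
\begin{equation}\label{eq:tri}
D(Y,Y)=1,\qquad D(X,Y)\ne0\ \Longrightarrow\ X=Y\text{ or }X<Y.
\end{equation}
We have $D(X^\op,Y^\op)=D(X,Y)$. For even words we also put
$$s(X,Y)=\sum_{Y'\in\{Y,Y^\op\}}D(X,Y').$$
By Frobenius reciprocity, $s(X,Y)$ is the multiplicity of the restriction of
$\Delta_X$ in the projective module of $\mathrm{SO}^\pm_{2n}(q)$ labelled by
$Y$. If $Y=Y^\op$ there are two such modules, and either can be used.

\subsection{Deligne--Lusztig characters}

Each family has a \emph{special} word, in which the letters $\up,\down$
alternate, starting with $\up$. Let $X^\#$ be the set of positions where $X$
differs from the special word of its family, and let $z$ be the number of
letters $\up,\down$ in $X$. The irreducible characters $\chi_E$ of $W_n$ are
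labelled by the words $E$ of defect $1$, and also by those of defect $0$.
Define a class function on $W_n$ by
\begin{equation}\label{eq:phi}
\varphi_X=2^{-\lfloor z/2\rfloor}\sum_E(-1)^{|X^\#\cap E^\#|}\chi_E,
\end{equation}
where $E$ runs over the words of defect $0$ or $1$ in the family of $X$.

\smallskip

Lusztig's theorem \cite[Thm.~4.23]{Lu84} states that
$\langle \mathrm{DL}_w,\Delta_X\rangle=\pm\varphi_X(w)$ for the
Deligne--Lusztig character $\mathrm{DL}_w$. Here $w\in W_n$ for odd $X$. For
even $X$ we restrict $\Delta_X$ to $\mathrm{SO}^+$ or $\mathrm{SO}^-$ and take
$w$ in $W'_n$ or $W'_nt$ respectively; the function $\varphi_X$ vanishes on the
other coset. The sign is $+$ except possibly for $\mathrm{SO}^-$, where it
depends only on the family.

\subsection{Generic decomposition numbers}

We need the following form of the results of Eteve.

\begin{theorem}[\cite{Et24,Et26}]\label{thm:eteve}
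Let $G$ be $\mathrm{SO}_{2n+1}$, $\mathrm{Sp}_{2n}$ or $\mathrm{SO}^\pm_{2n}$,
with Weyl group $W$. Let $\cP=\cH(W)R_t$ for $\mathrm{SO}^-_{2n}$, and
$\cP=\cH(W)$ otherwise. Let $\zeta$ have order $d$.
\begin{enumerate}
\item Over the fraction field of $\mathcal O$, the category $\Tr(\cH;\cP)$ is
split semisimple, and its simple modules correspond to the unipotent characters
of $G(q)$. The multiplicities in $\Tr(B)$ are those in
$\sum_w(-1)^{l(w)}(B:R_w)\,\mathrm{DL}_w$. (For $\mathrm{SO}^-$, the length of
$wt$ means that of $w\in W$.)
\item If $\ell$ is large enough and $q$ has order $d$ modulo $\ell$, the
multiplicities in the indecomposable objects of $\Tr(\cH;\cP)$ form the
unipotent decomposition matrix of $G(q)$.
\end{enumerate}
\end{theorem}

Let us explain how this is read off from those papers. In
\cite[\S1.1]{Et26} the unipotent blocks are identified with the trace of
Frobenius on Soergel bimodules over a completed group algebra, and $q$ is
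replaced by a variable, our $v^2$. The bimodules give projective modules with
the stated characters \cite[\S1.2]{Et24}. In degree zero, morphisms between
them are those of the horizontal trace, as in \cite{GHW}.

In \cite[\S1.2.2]{Et26} the decomposition matrices are obtained by specializing
one flat algebra. It is the endomorphism algebra of a generator in degree zero,
modulo torsion and modulo the invariants of positive degree, which act by
torsion. In characteristic zero the logarithm turns Frobenius into
$x_i\mapsto v^2x_i$, composed with the diagram automorphism. So this algebra
becomes the one defined by $\Tr(\cH;\cP)$. Passing from $\zeta$ to
characteristic $\ell$ changes the decomposition matrix for only finitely many
$\ell$ \cite{Th}. Finally, Eteve assumes that the centre is connected, which
for odd $\ell$ does not affect the unipotent decomposition matrix \cite{Ge}.

\smallskip

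For fixed $d$ and large $\ell$, the numbers $D(X,Y)$ for odd words and $s(X,Y)$
for even words are thus independent of $q$ and $\ell$. In particular
$\mathrm{SO}_{2n+1}$ and $\mathrm{Sp}_{2n}$ give the same numbers.

\smallskip

It is convenient to apply Alvis--Curtis duality. It sends $\mathrm{DL}_w$ to
$(-1)^{l(w)}\mathrm{DL}_w$ and $\Delta_X$ to $\Delta_{X^*}$. No sign appears in
the latter, since all unipotent cuspidal supports have even semisimple
$\mathbb F_q$-rank. Let $\check\Delta_X$ be the generic module corresponding to
$\Delta_{X^*}$, restricted to $\mathrm{SO}^\pm$ if $X$ is even. Similarly put
$\check P_Y=P_{Y^*}$, $\check D(X,Y)=D(X^*,Y^*)$ and
$\check s(X,Y)=s(X^*,Y^*)$. Then $Y$ is the unique smallest constituent of
$\check P_Y$, and
\begin{equation}\label{eq:dim}
\dim\check\Delta_X(\Tr B)=\pm\varphi_X([B]).
\end{equation}
This holds for singular bimodules as well.

\begin{lemma}\label{lem:recog}
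A generic module $M$ such that $\dim M(\Tr B)=\pm\varphi_X([B])$ for all $B$,
with a fixed sign, is isomorphic to $\check\Delta_X$.
\end{lemma}

\begin{proof}
Distinct families involve disjoint sets of characters of the Weyl group. Within
a family, the special character has the same non-zero coefficient in all the
dimension functions \eqref{eq:dim}. So $M$ has exactly one constituent in the
family of $X$ and no other. (If $X=X^\op$, there are two families with one
member each, and $M$ contains both once.) The sets $E^\#$ span the even sets of
positions of letters $\up,\down$. So \eqref{eq:phi} determines $X^\#$ up to
complement, that is, $X$ up to $\op$.
\end{proof}

\subsection{An inequality}

The following result holds for every odd $\ell\nmid q$, with odd words
labelling characters of symplectic groups.

\begin{prop}\label{prop:ineq}
If $X$ and $Y$ are compatible, then $D(X\up,Y\up)\ge D(X,Y)$.
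\end{prop}

\begin{proof}
Write $X_j=X\emp^j\up$ and $Y_j=Y\emp^j\up$. We show that $D(X_j,Y_j)$ is
non-increasing in $j$ and equals $D(X,Y)$ for large $j$.

\smallskip

Let $Q$ be obtained from $P_{Y_j}$ by Harish-Chandra induction, using the
projective cover of the trivial module on the factor $\mathrm{GL}_1(q)$. By
\eqref{eq:tri}, no constituent of $P_{Y_j}$ has a bead beyond the last bead of
$Y_j$. Hence $[Q:\Delta_{X_{j+1}}]=D(X_j,Y_j)$. Moreover $\Delta_{Y_{j+1}}$
occurs in $Q$, and no unipotent constituent of $Q$ is larger than $Y_{j+1}$. So
$P_{Y_{j+1}}$ is a summand of $Q$, and $D(X_{j+1},Y_{j+1})\le D(X_j,Y_j)$.

\smallskip

For large $j$ we use the idea behind the eta correspondence of Gurevich and
Howe \cite{GuH}. Let $G'$ be the group to which $X$ and $Y$ belong, of
dimension $2m$; we may assume $m>0$. Let $G$ be a large group such that
$(G',G)$ is a symplectic and even orthogonal dual pair, with orthogonal member
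of type $\varepsilon$. Let $\omega$ be the Weil representation over a large
enough complete discrete valuation ring $\bbO$ of residue characteristic
$\ell$.

By Pan's theorem \cite{Pa19}, recalled in \cite[\S3.3]{Pa20}, the symbols
paired with $X$ in $\omega$ arise from $X^\op$ as follows. If $\varepsilon=+$,
the defect increases by one, the partition in the top row gains a horizontal
strip, and the other partition loses one. If $\varepsilon=-$, the rows are
exchanged in this rule. One of these symbols is $\eta(X)=X^\op\emp^j\up$ for
$\varepsilon=+$, or $\eta(X)=X^\op\emp^j\down$ for $\varepsilon=-$. All the
others have their last bead further to the right. By invariance under $\op$, it
suffices to prove $D(\eta X,\eta Y)=D(X,Y)$ for both values of $\varepsilon$.

Take a totally isotropic subspace of dimension $2m$ for $G$, and let $H$ be the
unipotent radical of its stabilizer. If $G$ is orthogonal, extend $H$ by a
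reflection in the orthogonal factor of the Levi subgroup. Then $|H|$ is prime
to $\ell$. The form defining $G'$ gives a character $\psi$ of the centre of the
unipotent radical, whose stabilizer in $\mathrm{GL}_{2m}(q)$ is a copy of $G'$.

In the mixed model of $\omega$, the $\psi$-eigenspace is
$\bbO G'\otimes\omega_0$, where $\omega_0$ is an irreducible (Heisenberg)
representation of $H$. The member $G'$ of the dual pair acts by right
translations. The stabilizer of $\psi$ acts by left translations, tensored with
operators on $\omega_0$. Let $e_0\in\bbO H$ be a primitive idempotent belonging
to $\omega_0$. Then $e_0\omega\simeq\bbO G'$, and
$$e_0\,\bbO G\,e_0\longrightarrow\End_{G'}(e_0\omega)\simeq\bbO G'$$
is surjective. Furthermore $e_0$ kills the Weil representation of any other
form of dimension at most $2m$, because $\psi$ does not occur in it. If $G$ is
orthogonal, $e_0$ also kills $\mathrm{sgn}\otimes\omega$.

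Let $T$ be a symbol for $G$ whose last bead is at least as far to the right as
that of $\eta(Y)$. Removing this bead leaves a symbol of rank at most $m$. So,
up to $\op$, the symbol $T$ is $\eta$ of a symbol for a form of dimension at
most $2m$. By the previous paragraph, $e_0\Delta_T=0$ unless $T=\eta(Y')$ for a
symbol $Y'$ of $G'$. Since $e_0\omega$ is the regular representation, it
follows that $e_0\Delta_{\eta(X)}$ is the inflation of $\Delta_X$.

Lift a primitive idempotent of $\bbO G'$ belonging to $P_Y$ to a primitive
idempotent $e$ of $e_0\bbO Ge_0$. Then $\bbO Ge=P_T$ for some $T$, and
$D(\eta X,T)=D(X,Y)$ for all $X$. In particular $T=\eta(Y)$ or $T>\eta(Y)$.
Since $e_0\Delta_T\neq0$, we have $T=\eta(Y')$, with $D(Y',Y)=1$. Now
\eqref{eq:tri} gives $Y'=Y$.
\end{proof}

\section{Thick strands}\label{sec:thick}

We now compare the categories $\cJ_K=\Phi\cS(K,K)$ for different Weyl groups
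and translate the comparisons into identities between decomposition numbers.
In this section $d$ is fixed and $\ell$ is large.

\subsection{Fitting words}

The \emph{width} of a word of length $L$ with $2r+1$ beads is $L-r-1$. An odd
word \emph{fits} if its symbol is represented by a word of width $k$. By
\eqref{eq:SW}, the constituents of $U_n$ are the $\chi_E$ for which $E$ fits.
Two compatible words of width $0$ are equal, and the identities below are then
trivial. So the assumption $k\ge1$ is harmless.

\smallskip

By Corollary~\ref{cor:classes}, Proposition~\ref{prop:trace} and
\eqref{eq:dim}, the simple generic modules of $\Tr(\Phi\cH(W_n))$ are the
$\check\Delta_X$ for which $X$ fits. If $Y$ does not fit, then no constituent
of $\check P_Y$ does. Hence every indecomposable object of $\Tr(\cJ_K)$ is the
image of $\check P_Y$ for a fitting word $Y$. Its multiplicities are the
numbers $\check D(X,Y)$ with $X$ fitting.

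\begin{lemma}\label{lem:transfer}
Suppose given a graded monoidal equivalence $\Phi\cH(W_n)\simeq\cJ_K$ and an
order-preserving map $X\mapsto X'$ on fitting words. Assume that
$\varphi_{X'}([B'])=\varphi_X([B])$ whenever $\Phi B$ corresponds to $\Phi B'$.
Then $\check D(X',Y')=\check D(X,Y)$.
\end{lemma}

\begin{proof}
The two traces are equivalent. By Lemma~\ref{lem:recog}, $\check\Delta_{X'}$
corresponds to $\check\Delta_X$. The object corresponding to $\check P_Y$ is
indecomposable with smallest constituent $Y'$, so it is $\check P_{Y'}$.
\end{proof}

\subsection{A strand of maximal thickness}

\begin{prop}\label{prop:A}
For compatible odd words, $\check D(X\full,Y\full)=\check D(X,Y)$.
\end{prop}

\begin{proof}
Let $k$ be the width and $n$ the rank of $X$. Take $K=(0;1^n,N)$ in $W_{n+N}$.
Since $\bS_N$ is invertible, placing the identity of $\bS_N$ next to a bimodule
gives a fully faithful monoidal functor $\Phi\cH(W_n)\to\cJ_K$. We have
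$e_KU_{n+N}=U_n\otimes\Lambda^NV$. By Corollary~\ref{cor:classes} the two
categories have the same number of indecomposables, so the functor is an
equivalence.

In \eqref{eq:SW}, tensoring with $\Lambda^NV$ adds a row of length $k$ to
$\alpha$ and a row of length $k+1$ to $\beta$. On words this is
$E\mapsto E\full$, which does not affect the coefficients in \eqref{eq:phi}. We
conclude by Lemma~\ref{lem:transfer}.
\end{proof}

\subsection{A mirror of maximal thickness}

Two exact sequences show that certain Soergel bimodules become standard under
$\Phi$.

\begin{lemma}\label{lem:exact}
\begin{enumerate}
\item For $K=(k;1)$ there is $\tau\in\cS(K,K)$ with
$\Phi\tau\simeq1_{\bM_k}\otimes\Phi R_t[1]$, where $t$ changes the sign of the
last variable. Its class acts on $e_KU_{k+1}$ as $-t$.
\item The symmetry $\bS_N\otimes\bS_1\to\bS_1\otimes\bS_N$ is, up to
suspension, the image of a singular Soergel bimodule. The class of that
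bimodule acts as a non-zero multiple of the exchange of tensor factors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Put $x=x_{k+1}$ and $p(T)=\prod_{i\le k}(T^2-x_i^2)$. With $K'=(k+1;\,)$ we
have
$$R^K\otimes_{R^{K'}}R^K=R^K[x']/\big((x'^2-x^2)p(x')\big).$$
This bimodule is killed by $\Phi$. Let $\tau$ be its quotient by $(x'-x)p(x')$.
It is the equivariant cohomology of the variety of pairs of orthogonal lines in
a symplectic space of dimension $2k+2$. That is a smooth Schubert variety, so
$\tau$ is a singular Soergel bimodule. The kernel of the quotient map is $R^K$,
with the right action twisted by $x\mapsto-x$.

(2) Put $x=x_{N+1}$ and $p(T)=\prod_{i\le N}(T-x_i)$, and let $K=(0;N,1)$. The
bimodule from $K$ to $(0;1,N)$ obtained by merging the two strands is
$R^K[x']/((x'-x)p(x'))$. It is killed by $\Phi$, since $\Lambda^{N+1}V=0$. Its
quotient by $p(x')$ is the Soergel bimodule which passes through $(0;1,N-1,1)$.
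The kernel is the bimodule giving the symmetry.

In both cases the triangle attached to the exact sequence gives the
isomorphism, and additivity gives the class.
\end{proof}

\begin{prop}\label{prop:B}
\begin{enumerate}
\item For compatible even words,
$$\sum_{Y'\in\{Y,Y^\op\}}\check D(X\up,Y'\up)=\check s(X,Y).$$
\item For compatible odd words,
$\check D(X\full,Y\full)=\check s(X\down,Y\down)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $k$ be the width and $k+m$ the rank of $X\up$ in case (1), or of $X\full$
in case (2). If $m=0$ then $X=Y$ and there is nothing to prove. Take
$K=(k;1^m)$. Since $\bM_k$ is invertible, we may regard $\cJ_K$ as a full
subcategory of $\End(\bS_1^{\otimes m})$.

\smallskip
\emph{The functor.} The category $\cJ_K$ contains the $\Phi B_{s_i}$ and the
invertible object $\Phi\tau=\Phi R_t[1]$. Conjugating $\Phi B_{s_1}$ by
$\Phi\tau$ gives $\Phi B_{ts_1t}$. So $\cJ_K$ contains $\cA=\Phi\cH(W'_m)$. We
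have $e_KU_{k+m}=\Lambda^kV_-\otimes U_m$, and the classes of the objects of
$\cA$ and $\cA\cdot\Phi\tau$ span the image of $\C W_m$. By
Corollary~\ref{cor:classes}, every indecomposable of $\cJ_K$ lies in $\cA$ or
in $\cA\cdot\Phi\tau$.

Fix one of the groups $\mathrm{SO}^\pm_{2m}$, and let $\cP$ be as in
Theorem~\ref{thm:eteve}. Applying $\Phi$, followed by $[1]$ in the case of
$\mathrm{SO}^-$, gives a functor
$$\Psi:\Tr(\cH(W'_m);\cP)\longrightarrow\Tr(\cJ_K).$$
Conjugation by $R_t$ is an autoequivalence $P\mapsto P^t$ of the source, and
$\Phi\tau$ provides a natural isomorphism $c:\Psi P\to\Psi P^t$. By
Proposition~\ref{prop:full} for $W'_m$ and the description of $\cJ_K$, every
morphism $\Psi P\to\Psi P'$ has the form $\Psi(g)+\Psi(g')\circ c$.

The radical of the source is stable under $P\mapsto P^t$. Hence its image
generates a topologically nilpotent ideal. Consequently, if $P$ and $P'$ are
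indecomposable and $P'\not\simeq P,P^t$, then
\begin{equation}\label{eq:disjoint}
\Psi P\text{ and }\Psi P'\text{ have no common non-zero summand.}
\end{equation}
By \eqref{eq:dim} and Lemma~\ref{lem:recog}, $\check P_Y^{\,t}$ has the same
label $Y$, up to $\op$.

\smallskip
\emph{The generic modules.} Let $T$ be an odd word of width $k$ ending in $\up$
or $\full$. Let $T^-$ be obtained by removing the top bead in the last
position. Tensoring with $\Lambda^kV_-$ adds a row of length $k$ to $\alpha$.
So for fitting $E$, the character $\chi_E$ acts on the classes of $\cS(K,K)$ as
$\chi_{E^-}$ does on $\C W_m$ if $E$ ends in $\up$ or $\full$, and by zero
otherwise.

If $T$ ends in $\up$, formula \eqref{eq:phi} shows that $\varphi_T$ becomes
$\varphi_{T^-}$ term by term. If $T$ ends in $\full$, then $\varphi_T$ becomes
twice the part of $\varphi_{T^-}$ indexed by words ending in $\down$. The
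remaining terms are paired with these by $\op$, so on the coset which supports
$\varphi_{T^-}$ we again obtain $\varphi_{T^-}$. In this second case the other
coset is accounted for by $(T^\op)^-$.

By Lemma~\ref{lem:recog}, the pull-back of $\check\Delta_T$ along $\Psi$ is
$\check\Delta_{T^-}$ if $T^-$ belongs to the chosen group. It is zero if
neither $T$ nor $T^\op$ gives a word for that group. All other fitting modules
pull back to zero.

\smallskip
\emph{The projective objects.} For a word $Y_1$ of the chosen group, call $T$ a
\emph{lift} of $Y_1$ if $T^-\in\{Y_1,Y_1^\op\}$. The multiplicity of
$\check\Delta_T$ in $\Psi\check P_{Y_1}$ is $\check s(T^-,Y_1)$. By
\eqref{eq:tri}, the lifts of $Y_1$ are minimal constituents of
$\Psi\check P_{Y_1}$ and have multiplicity one. So each lift $T$ contributes
one summand $\check P_T$. Any summand $\check P_T$ is, for the same reason, a
summand of $\Psi\check P_{T^-}$. By \eqref{eq:disjoint}, $T$ is then a lift of
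$Y_1$. Thus
$$\Psi\check P_{Y_1}=\bigoplus_{T\text{ lift of }Y_1}\check P_T .$$
The lifts of $Y\emp$ are $Y\up$ and $Y^\op\up$, and the only lift of $Y\down$
is $Y\full$. Taking multiplicities gives (1) and (2).
\end{proof}

\subsection{Complementary strands}

\begin{prop}\label{prop:C}
For compatible odd words, $\check D(\overline X,\overline Y)=\check D(X,Y)$.
\end{prop}

\begin{proof}
Let $n$ be the rank of $X$. A word of rank $n$ with more than $2n+1$ beads
begins with $\full$. By Proposition~\ref{prop:A}, adding or deleting an initial
$\full$ in $X$ and $Y$ changes neither side. So we may assume that there are
$2n+1$ beads. Let $k$ be the width and take
$$K=(k;(N-1)^n)\quad\text{in}\quad W_{k+2kn}.$$
By Lemma~\ref{lem:knorrer}, we can identify $\End(\bM_k\otimes\bS_{N-1}^{\otimes n})$
with $\End((\bS_1^\vee)^{\otimes n})$. The latter contains $\Phi\cH(W_n)$,
formed with the potential $-f$. We claim that this subcategory is $\cJ_K$.

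\smallskip
\emph{The generator $B_t$.} Let $F$ be the bimodule from $(k;N-1)$ to $(k-1;N)$
passing through $(k-1;1,N-1)$. Let $\iota:\bM_1\to\bS_1$ be given by
$\C[x^2]\subset\C[x]$. Then
$$\Phi F=(1\otimes\mu)\circ(1\otimes\iota\otimes1)\circ(\nu\otimes1).$$
As $\mu$ and $\nu$ are perfect, $\Phi F$ is identified with the transpose of
$\iota$. Therefore $\Phi(F^\dagger F)$ is identified with the transpose of
$\iota\iota^\dagger=B_t$, which is again $B_t$.

\smallskip
\emph{The generators $B_{s_i}$.} Let $F'$ be the bimodule from $(0;N-1,N-1)$ to
$(0;N,N-2)$ passing through $(0;N-1,1,N-2)$, and put $C=F'^\dagger F'$.
Identify $\Lambda^{N-1}V$ with $V^*\otimes\Lambda^NV$. The class of $C$ factors
through $\Lambda^NV\otimes\Lambda^{N-2}V$, so it is a non-zero multiple of the
projector onto $\Lambda^2V^*$.

Consider the perfect pairing
$$\Pi:\bS_1^{\otimes2}\otimes\bS_{N-1}^{\otimes2}\longrightarrow\bS_N^{\otimes2}$$
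which applies $\mu$ to the two middle factors, moves $\bS_N$ past the first
factor, and applies $\mu$ again. By Lemma~\ref{lem:exact}(2), $\Pi$ is up to
suspension the image of a singular Soergel bimodule. Its class is a multiple of
the natural pairing of $V^{\otimes2}$ with $(V^*)^{\otimes2}$. The class of
$B_{s_1}$ is twice the projector onto $\Lambda^2V$.

So $\Pi\circ(B_{s_1}\otimes1)$ and $\Pi\circ(1\otimes C)$ have proportional
non-zero classes. By Corollary~\ref{cor:classes} they have the same
indecomposable summands. As $\Pi$ is perfect, $\Phi C$ is identified with a sum
of copies of the transpose of $B_{s_1}$, which is $B_{s_1}$.

\smallskip
\emph{The equivalence.} We have shown that $\Phi\cH(W_n)\subset\cJ_K$. Now
\begin{equation}\label{eq:dualrep}
e_KU_{k+2kn}\simeq(V^*)^{\otimes n}\otimes\Lambda^kV_-\otimes(\Lambda^NV)^{\otimes n}.
\end{equation}
Its $\Gamma$-endomorphism algebra has the same dimension as that of $U_n$. By
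Corollary~\ref{cor:classes} the inclusion is an equality.

\smallskip
\emph{The labels.} The class of $F^\dagger F$ factors through
$\Lambda^{k-1}V_-\otimes\Lambda^NV$, so it is a multiple of the projector of
the first factor $V^*$ onto $V_-^*$. Together with the description of $[C]$,
this shows that the equivalence induces on classes the natural action of $W_n$
on $\det\otimes(V^*)^{\otimes n}$.

By \eqref{eq:SW} and \eqref{eq:dualrep}, the character $(\alpha,\beta)$ of
$W_n$ then corresponds to the following character of $W_{k+2kn}$. Its first
partition is the complement of $\alpha$ in a rectangle with $n+1$ rows of
length $k$. Its second is the complement of $\beta$ in a rectangle with $n$
rows of length $k+1$. On words with $2n+1$ beads, a bead in position $i$ moves
to position $k+n-i$. That is, $E$ corresponds to $\overline E$.

The reverse of a special odd word is special, so reversal preserves the
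coefficients in \eqref{eq:phi}. Lemma~\ref{lem:transfer} completes the proof.
\end{proof}

\section{Removal and reversal of words}\label{sec:main}

We can now prove the main theorem. It is a formal consequence of the inequality
of Section~\ref{sec:groups} and the identities of Section~\ref{sec:thick}.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be compatible words, and let $a$ and $b$ be any words. There is
an integer $\ell_0$, depending only on the lengths of these words, such that
$$[P_{aYb}:\Delta_{aXb}]=[P_Y:\Delta_X]=[P_{\overline Y}:\Delta_{\overline X}]$$
for every odd prime power $q$ and every prime $\ell>\ell_0$ not dividing $q$.
\end{theorem}

\begin{proof}
Only finitely many ranks occur in the argument. For all but finitely many $d$,
the prime $\ell$ divides the order of none of the groups of these ranks, and
the statement is trivial. So we may fix $d$ and take $\ell$ large.

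Apply the involution $X\mapsto X^*$ to Propositions~\ref{prop:A},
\ref{prop:B} and~\ref{prop:C}, and use invariance under $\op$. For compatible
words we obtain
\begin{align}
\textstyle\sum_{Y'\in\{Y,Y^\op\}}D(\up X,\up Y')&=s(X,Y)&&\text{for $X,Y$ even,}\label{eq:1}\\
s(\up X,\up Y)&=D(X,Y)&&\text{for $X,Y$ odd,}\label{eq:2}\\
D(\overline X,\overline Y)&=D(X,Y)&&\text{for $X,Y$ odd.}\label{eq:3}
\end{align}

Suppose first that $X$ and $Y$ are even. By \eqref{eq:1}, \eqref{eq:3} and
Proposition~\ref{prop:ineq},
$$s(\overline X,\overline Y)=\sum_{Y'\in\{Y,Y^\op\}}D(X\up,Y'\up)\ \ge\
\sum_{Y'\in\{Y,Y^\op\}}D(X,Y')=s(X,Y).$$
The same holds with $X,Y$ replaced by $\overline X,\overline Y$. So there is
equality, and hence equality term by term:
\begin{equation}\label{eq:4}
s(\overline X,\overline Y)=s(X,Y),\qquad D(X\up,Y\up)=D(X,Y)
\qquad\text{for $X,Y$ even.}
\end{equation}

Next suppose that $X$ and $Y$ are odd. By Proposition~\ref{prop:ineq},
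\eqref{eq:4}, \eqref{eq:2} and \eqref{eq:3},
$$D(X,Y)\le D(X\up,Y\up)\le s(X\up,Y\up)=s(\up\overline X,\up\overline Y)
=D(\overline X,\overline Y)=D(X,Y).$$
Therefore
\begin{equation}\label{eq:5}
D(X\up,Y\up)=s(X\up,Y\up)=D(X,Y)\qquad\text{for $X,Y$ odd.}
\end{equation}

Return to even $X$ and $Y$. Using in turn \eqref{eq:4}, \eqref{eq:3},
\eqref{eq:5}, \eqref{eq:2} and \eqref{eq:4}, we find
\begin{align*}
D(\overline X,\overline Y)&=D(\overline X\up,\overline Y\up)=D(\up X,\up Y)\\
&=s(\up X\up,\up Y\up)=D(X\up,Y\up)=D(X,Y).
\end{align*}

Thus reversal preserves $D$ for words of either parity, and so does appending
$\up$ on the right. Conjugating by $\op$ gives the same for $\down$. Appending
$\emp$ on the right or $\full$ on the left does not change the symbols. By
reversal, each of the four letters can be appended on either side.
\end{proof}

Appending $\up$ or $\down$ changes the defect by one. It thus passes between
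types $B/C$ and types $D/{}^2D$, and between Harish-Chandra series. The
unipotent characters of a given group can be represented by pairwise compatible
words, so we may append the same word to all of them. This gives the following
reduction.

\begin{corollary}\label{cor:types}
Let $G$ be one of $\mathrm{SO}_{2n+1}$, $\mathrm{Sp}_{2n}$,
$\mathrm O^\pm_{2n}$. For $\ell$ large enough with respect to $n$:
\begin{enumerate}
\item each of the four series of groups has a member $G'$ such that the
unipotent decomposition matrix of $G(q)$ is a submatrix of that of $G'(q)$;
\item the square submatrix belonging to any Harish-Chandra series of $G(q)$ is
a submatrix of the one belonging to the principal series of some
$\mathrm{Sp}_{2n'}(q)$.
\end{enumerate}
\end{corollary}

Every decomposition number is equal to one for which the two words differ in
both their first and their last letter, unless the words are equal. In the
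other direction, the theorem enlarges the range of every known result. For
instance, suppose that $X$ and $Y$ are odd words to which the formula of Dudas
and Norton \cite[Thm.~4.1]{DN23} applies. Then for large $\ell$ the same
parabolic Kazhdan--Lusztig polynomial computes $[P_{aYb}:\Delta_{aXb}]$ for all
$a$ and $b$, although these symbols need not be $d$-small.

\begin{example}
Let $\ell$ divide $q+1$. The Steinberg character of $\mathrm{Sp}_4(q)$ has word
$\up\full\full\emp$, and the cuspidal unipotent character has word
$\full\down\down\down$. For $\ell>3$ the corresponding decomposition number is
$2$, by Okuyama and Waki \cite{OW}. Hence
$$[P_{a\,\full\down\down\down\,b}:\Delta_{a\,\up\full\full\emp\,b}]=2$$
for all words $a,b$ and all large enough $\ell$ dividing $q+1$. With $a$ empty
and $b=\down$, this is an entry in the column of a cuspidal character of
$\mathrm O_8^+(q)$. With $a=\up^{2r}$, $r\ge2$, and $b$ empty, the two words
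have defects $2r+1$ and $2r-3$. So for every $r\ge2$ there is a symplectic
group in which the series above the cuspidal characters of ranks $r^2+r$ and
$(r-2)^2+(r-2)$ are linked by a decomposition number equal to $2$.
\end{example}

\end{document}
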